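\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fd}{\mathfrak d}
\newcommand{\bm}{\mathbf m}
\newcommand{\bn}{\mathbf n}
\newcommand{\bz}{\mathbf z}
\newcommand{\bh}{\mathbf h}
\newcommand{\wt}{\widetilde}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
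\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{The Siegel--Whittaker period formula on metaplectic $\Sp_{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Qiu's Whittaker period formula on $\wt{\SL}_2$ to Fourier coefficients along the Siegel parabolic of $\wt{\Sp}_{2n}$, for every $n$ and every number field. The formula holds for all square-integrable automorphic representations of Duke--Imamo\u{g}lu--Ikeda type, cuspidal or residual, with no condition at the ramified or archimedean places. Its constant is $\frac12$ in every rank. In rank at least three, a period relation of this kind had been proved for holomorphic forms of level one over $\mathbb Q$.
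\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

Qiu's Whittaker period formula on metaplectic $\SL_2$ \cite{Q1} is the first of a series of formulas, one in each rank, for Fourier coefficients indexed by quadratic forms.

Let $F$ be a number field with adele ring $\A$, and fix a nontrivial character $\psi$ of $\A/F$. Let $\sigma=\otimes\sigma_v$ be an irreducible square-integrable automorphic representation of the metaplectic double cover $\wt{\Sp}_{2n}(\A)$. Write $\bn(x)=\left(\begin{smallmatrix}1&x\\&1\end{smallmatrix}\right)$ for a symmetric $n\times n$ matrix $x$. A nondegenerate $T\in\Sym_n(F)$ determines the global \emph{Siegel--Whittaker functional}
\[
\ell_T(\varphi)=\int_{\Sym_n(\A)/\Sym_n(F)}\varphi(\bn(x))\,\psi(-\tr Tx)\,dx,\qquad \varphi\in\sigma .
\]
Its local counterpart is
\[
\cL_T(\varphi_{1,v},\varphi_{2,v})=\int_{\Sym_n(F_v)}\big(\sigma_v(\bn(x))\varphi_{1,v},\varphi_{2,v}\big)\,\psi_v(-\tr Tx)\,dx .
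\]
All adelic groups carry Tamagawa measures, and the local inner products multiply to the Petersson product. The local integral may diverge, and we regularize it as Qiu does for $n=1$. The Fourier transform of the matrix coefficient is a measure with a smooth density on the nondegenerate matrices, and $\cL_T$ is the value of this density at $T$.

For $n\geq2$, the space of local functionals transforming like $\ell_T$ is usually infinite dimensional. The natural setting for an Euler product is the following. Let $\pi$ be a cuspidal automorphic representation of $\PGL_2(\A)$, so that $\pi_v=\pi(\mu_v,\mu_v^{-1})$ is a principal series for almost all $v$. Let $I_n(\mu_v)$ be the representation unitarily induced from the character $\chi_\psi^n\cdot\mu_v\circ\det$ of the Siegel parabolic, where $\chi_\psi$ is the genuine character appearing in the Weil representation. We say that $\sigma$ is \emph{of type $(\pi,n)$} if
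\[
\sigma_v\cong I_n(\mu_v)\quad\text{for almost all } v .
\]
Such a $\sigma$ is genuine for odd $n$ and factors through $\Sp_{2n}(\A)$ for even $n$. As $\pi$ varies, the representations of type $(\pi,1)$ are exactly the genuine cuspidal representations orthogonal to the elementary theta series, which are the ones treated in \cite{Q1}. For $n=2$ one obtains the Saito--Kurokawa representations \cite{PS}. In higher rank the class contains the lifts of Ikeda \cite{I2} and of Ikeda--Yamana \cite{IY}.

Let $\chi_a$ be the quadratic character attached to $a\in F^\times$. Using complete $L$-functions, put
\[
\Lambda_n(\pi,T)=\frac{L(\frac12,\pi\otimes\chi_{\det T})\prod_{j=1}^n\zeta_F(2j)}
{\prod\limits_{\substack{1\le j\leq n\\ j\text{ odd}}}L(j,\pi,\ad)\prod\limits_{\substack{1\le j\leq n\\ j\text{ even}}}\zeta_F(j)}
\times\begin{cases}1,&n\text{ odd},\\ L\big(\frac{n+1}2,\pi\otimes\chi_{-1}^{n/2}\big)^{-1},&n\text{ even},\end{cases}
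\]
and let $\Lambda_{n,v}(\pi,T)$ be the same expression in the local factors at $v$.

\textbf{Our main result} is the period formula for all representations of type $(\pi,n)$. It comes with a companion formula for Fourier--Jacobi coefficients. Let $J\subset\Sp_{2n}$ be the Jacobi group whose center consists of the elements $\bz(x)=\bn(\diag(x,0,\dots,0))$, and put $\varphi_a(g)=\int_{\A/F}\varphi(\bz(x)g)\psi(-ax)\,dx$.

\begin{theorem*}
Let $F$ be any number field, let $n\geq1$, and let $\sigma$ be an irreducible square-integrable automorphic representation of $\wt{\Sp}_{2n}(\A)$ of type $(\pi,n)$. Let $\varphi_i=\otimes\varphi_{i,v}$ $(i=1,2)$ be smooth vectors in $\sigma$.
\begin{itemize}
\item[(1)] For every nondegenerate $T\in\Sym_n(F)$,
\[
\ell_T(\varphi_1)\overline{\ell_T(\varphi_2)}=\frac12\cdot\Lambda_n(\pi,T)\prod_v\frac{\cL_T(\varphi_{1,v},\varphi_{2,v})}{\Lambda_{n,v}(\pi,T)} .
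\]
\item[(2)] If $n\geq2$, then for every $a\in F^\times$,
\[
\int_{J(F)\backslash J(\A)}\varphi_{1,a}(j)\overline{\varphi_{2,a}(j)}\,dj
=\prod_v\int_{F_v}\big(\sigma_v(\bz(x))\varphi_{1,v},\varphi_{2,v}\big)\psi_v(-ax)\,dx .
\]
\end{itemize}
\end{theorem*}

\noindent Almost all factors in (1) equal $1$. In (2) the local integrals are regularized in the same way, and the product converges absolutely. Uniqueness of the local functionals at the bad places is not assumed. It is a consequence of the formula.

\begin{corollary*}
Let $\sigma$ be as in the Theorem.
\begin{itemize}
\item[(i)] For every place $v$ and every nondegenerate $T\in\Sym_n(F_v)$, the form $\cL_T$ on $\sigma_v$ has rank at most one. At a finite place, this rank is the dimension of the space of functionals on $\sigma_v$ that transform under $\bn(x)$ by $\psi_v(\tr Tx)$.
\item[(ii)] For nondegenerate $T\in\Sym_n(F)$, the functional $\ell_T$ is nonzero on $\sigma$ if and only if $L(\frac12,\pi\otimes\chi_{\det T})\neq0$ and $\cL_T\neq0$ on every $\sigma_v$.
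\item[(iii)] $\sigma$ has multiplicity one in the discrete spectrum. For given $\pi$ and nondegenerate $T$, the functional $\ell_T$ is nonzero on at most one representation of type $(\pi,n)$.
\end{itemize}
\end{corollary*}

Let us compare this with earlier work.\\

(a) For $n=1$, part (1) is the theorem of \cite{Q1}. It goes back to Waldspurger \cite{W2} and, over totally real fields, to Baruch--Mao \cite{BM}; see also \cite{CQ}. Lapid and Mao \cite{LM1,LM2} generalize this case in another direction, to generic representations and the maximal unipotent subgroup. The two directions meet only at $n=1$, since representations of type $(\pi,n)$ are neither generic nor tempered when $n\geq2$.\\

(b) For $n=2$, the Petersson norm of a holomorphic Saito--Kurokawa lift of level one was determined by Kohnen--Skoruppa \cite{KS}. Qiu \cite{Q2} studied the Bessel periods of Saito--Kurokawa representations over number fields. There the theta correspondence between $\wt{\SL}_2$ and $\SO_5$ is available, a tool special to $n=2$.\\

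(c) For even $n$, Ikeda \cite{I3} conjectured a formula for the Petersson norm of his holomorphic lift of level one over $\mathbb Q$. Katsurada and Kawamura \cite{KK} proved it by evaluating Rankin--Selberg series in terms of explicit local Siegel series. This is the closest result known to us. The Theorem allows both parities of $n$, any number field, any ramification, any archimedean components, and residual representations.\\

The proof is by induction on $n$. As in Ikeda's work \cite{I1,I2}, the Fourier--Jacobi coefficient of index $a$ takes type $(\pi,n)$ to type $(\pi\otimes\chi_a,n-1)$. The formula in rank $n-1$ therefore gives the formula in rank $n$, except that the factor at a finite set $\Sigma$ of places is an unknown Hermitian form $h_T$. It also relates $h_{T_1}$ to $h_{T_2}$ when $T_1$ and $T_2$ are equivalent over $F_\Sigma$ and represent a common number. With the Hasse--Minkowski theorem, this shows that $h_T$ extends to a covariant function of $T\in\Sym_n(F_\Sigma)$. We then sum the norms of the Fourier--Jacobi coefficients over $a$, an idea taken from \cite{KS}. In the limit, $h_T\,dT$ is identified with the spectral measure of the Siegel unipotent radical, which says that $h_T=\cL_T$. No computation is made at a bad place.

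The case $n=1$ is quoted from \cite{Q1} and \cite{W1,W3}. The other results we use are stated where they are needed, and Arthur's classification is not among them. We do not determine which representations of type $(\pi,n)$ exist.

\setcounter{section}{-1}
\section{Notations}

The fields $F_v$ carry the measures self-dual for $\psi_v$. At a finite place, $\cO_v$ is the ring of integers and $q_v$ the size of the residue field. For a finite set $\Sigma$ of places, $F_\Sigma=\prod_{v\in\Sigma}F_v$ has the module $|\cdot|_\Sigma$, and $\A^\Sigma$ is the ring of adeles outside $\Sigma$. We write $[H]=H(F)\backslash H(\A)$; all quotients over which we integrate have volume $1$. For a Hermitian form $B$ we abbreviate $B(\varphi,\varphi)$ to $B(\varphi)$. The exponent $e(\mu)$ of a quasi-character is defined by $|\mu|=|\cdot|^{e(\mu)}$.

Let $\Sym_n^*$ be the set of invertible symmetric matrices, and put $T[g]={}^tgTg$. A \emph{class} is an orbit of $\GL_n(F_\Sigma)$ on $\Sym_n^*(F_\Sigma)$; classes are open. We use $dx=\prod_{i\leq j}dx_{ij}$, and $dT$ is the dual measure for the pairing $\psi(\tr Tx)$. For a row vector $y$ of length $n-1$, put $u(y)=\left(\begin{smallmatrix}1&y\\&1_{n-1}\end{smallmatrix}\right)$. On the set where $T_{11}$ is invertible we have the coordinates
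\begin{equation}\label{coord}
T=\big((a)\perp T'\big)[u(y)],\qquad dT=|2a|^{n-1}\,da\,dy\,dT' .
\end{equation}

The group $G_n=\Sp_{2n}$ acts on the right on row vectors in $F^n\oplus F^n$. The Siegel parabolic $P_n$ stabilizes $X=0\oplus F^n$. It is generated by $N=\{\bn(x)\}$ and the elements $\bm(g)=\diag(g,{}^tg^{-1})$. Put $\bh(t)=\bm(\diag(t,1,\dots,1))$. Let $\xi_0$ be the first basis vector of $X$. Its stabilizer is $J=V\rtimes G_{n-1}$, where $V$ is a Heisenberg group with center $Z=\{\bz(x)\}$. The group $J$ contains $N$ and the elements $\bm(u(y))$.

A tilde denotes the preimage in the metaplectic cover. The cover splits canonically over unipotent subgroups, over $G_n(F)$, and over $K_v=G_n(\cO_v)$ for odd $v$. Where the choice does not matter, an element of $G_n$ stands for either of its lifts.

Over a local field $k$, the Weil representation $\omega_a$ of $\wt G_n(k)$ on $\cS(k^n)$ satisfies
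\[
\omega_a(\bn(x))\Phi(r)=\psi(a\,rx\,{}^tr)\Phi(r),\qquad
\omega_a(\wt m)\Phi(r)=\chi_\psi(\wt m)\chi_a(\det g)|\det g|^{1/2}\Phi(rg),
\]
where $\wt m$ lies over $\bm(g)$. This defines $\chi_\psi$, and $\chi_\psi^2=\chi_{-1}\circ\det$. Restricting functions to the hyperplane $r=(1,y)$ gives a representation $\omega_a^J$ of $\wt J(k)$ on $\cS(k^{n-1})$. It is irreducible under $V(k)$, with central character $\psi_a=\psi(a\,\cdot)$. The element $\bm(u(y))$ acts by translation by $y$, and $\wt G_{n-1}(k)$ acts by its own Weil representation.

We use the Stone--von Neumann theorem in the following form, over $F_\Sigma$ or $\A$. A unitary representation of $\wt J$ on which $Z$ acts by $\psi_a$ is the tensor product of $\omega_a^J$ with a unitary representation $\tau$ of $\wt G_{n-1}$. Its smooth vectors are Schwartz functions $y\mapsto f_y$ with values in the smooth vectors of $\tau$.

Finally, ``$t\to0$'' means that $t$ is the idele with component $s\in(0,1]$ at all archimedean places and $1$ at all finite places, and that $s\to0$.

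\section{Spectral Densities and Mean Values}

This section contains two analytic tools: the regularization of the local integrals, and a mean value lemma for Euler products.

\subsection{Spectral densities}

Let $\sigma$ be a unitary representation of $\wt G_n(F_\Sigma)$. For vectors $\varphi_1,\varphi_2$, let $\nu_{\varphi_1,\varphi_2}$ be the finite measure on $\Sym_n(F_\Sigma)$ such that
\[
(\sigma(\bn(x))\varphi_1,\varphi_2)=\int\psi(\tr Tx)\,d\nu_{\varphi_1,\varphi_2}(T).
\]
Write $\nu_\varphi=\nu_{\varphi,\varphi}$. For a Schwartz function $\rho$ on $\Sym_n(F_\Sigma)$, put $\sigma(\rho)=\int\rho(x)\sigma(\bn(x))\,dx$ and $\hat\rho(T)=\int\rho(x)\psi(\tr Tx)\,dx$. Then
\begin{equation}\label{planch}
\|\sigma(\rho)\varphi\|^2=\int|\hat\rho|^2\,d\nu_\varphi .
\end{equation}
A family of Hermitian forms $h_T$ on the smooth vectors, indexed by $T\in\Sym_n^*(F_\Sigma)$, is called \emph{covariant} if
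\begin{equation}\label{cov}
h_{T[g]}(\varphi)=|\det g|_\Sigma^{-n-1}\,h_T\big(\sigma(\bm(g))\varphi\big),\qquad g\in\GL_n(F_\Sigma).
\end{equation}

\begin{lemma}\label{density}
Let $\varphi_1,\varphi_2$ be smooth vectors.
\begin{itemize}
\item[(i)] On $\Sym_n^*(F_\Sigma)$, the measure $\nu_{\varphi_1,\varphi_2}$ has a smooth density $\cL_T(\varphi_1,\varphi_2)$. The $\cL_T$ are a covariant family of continuous positive semi-definite forms. They transform under $\bn(x)$ by $\psi(\tr Tx)$ in the first variable.
\item[(ii)] The image of $\nu_{\varphi_1,\varphi_2}$ under $T\mapsto T_{11}$ has a smooth density $\cJ_a(\varphi_1,\varphi_2)$ on $F_\Sigma^\times$. The form $\cJ_a$ is $\wt J(F_\Sigma)$-invariant.
\item[(iii)] Suppose $\Sigma$ consists of one finite place. Then $\cL_T(\varphi_1,\varphi_2)$ is the integral of $(\sigma(\bn(x))\varphi_1,\varphi_2)\psi(-\tr Tx)$ over any sufficiently large lattice. The form $\cL_T$ is positive definite on the corresponding twisted $N$-coinvariants. The same holds for $\cJ_a$ and $Z$.
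\end{itemize}
\end{lemma}

\begin{proof}
Applying $\sigma(\bm(g))$ to both vectors pulls the measure back under $T\mapsto T[g]$. Hence the measure is invariant under an open subgroup of $\GL_n$ at each finite place. At the archimedean places, each of its iterated Lie derivatives is a finite sum of measures attached to derivatives of $\varphi_1$ and $\varphi_2$. The orbit maps are submersive on $\Sym_n^*$, so the Sobolev lemma gives a smooth density, bounded locally by continuous seminorms of $\varphi_1$ and $\varphi_2$. The other assertions of (i) are inherited from the measures.

The same argument with $\bh(t)$ proves (ii), the invariance coming from the fact that $\wt J$ centralizes $Z$.

In (iii), the integral over a lattice $N_0$ equals $\vol(N_0)\,\nu_{\varphi_1,\varphi_2}(T+N_0^\perp)$. This is $\cL_T(\varphi_1,\varphi_2)$ once $N_0$ is large. It also equals $\vol(N_0)(p\varphi_1,p\varphi_2)$, where $p$ is the projector attached to $N_0$ and the character. A vector has image zero in the coinvariants exactly when $p$ kills it for large $N_0$.
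\end{proof}

The local integral in part (2) of the Theorem is, by definition, $\cJ_a$.

\subsection{A mean value}

Suppose that $\Sigma$ contains the archimedean places and that $\psi$ is unramified outside $\Sigma$.

\begin{lemma}\label{mean}
For $v\notin\Sigma$, let $w_v\geq0$ be a continuous function on $F_v$, supported on $\cO_v$ and of integral $1$. Assume that, for a constant $C$,
\[
|w_v-1|\leq Cq_v^{-1/4}\ \text{ on }\cO_v,\qquad |w_v-1|\leq Cq_v^{-5/4}\ \text{ on }\cO_v^\times .
\]
Put $w(a)=\prod_{v\notin\Sigma}w_v(a)$. Then for $\beta\in C_c(F_\Sigma^\times)$,
\[
\lim_{t\to0}\ |t|^2\sum_{a\in F^\times}w(a)\beta(at^2)=\int_{F_\Sigma}\beta(a)\,da .
\]
\end{lemma}

\begin{proof}
Only $\Sigma$-integers $a$ contribute. Let $w^Y(a)$ be the product of the factors with $q_v\leq Y$. With $w^Y$ in place of $w$, the sums over $\Sigma$-integers are Riemann sums and have the asserted limit.

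For a squarefree ideal $\fd$ of the ring of $\Sigma$-integers, put $c(\fd)=\prod_{v\mid\fd}Cq_v^{-1/4}$. The hypotheses give
\[
|w(a)-w^Y(a)|\ll\epsilon_Y\sum_{\fd\mid a}c(\fd)+\sum_{\fd\mid a,\ \mathrm N\fd>Y}c(\fd),
\]
where $\epsilon_Y\to0$ as $Y\to\infty$. There are $O(|t|^{-2}/\mathrm N\fd)$ nonzero $a\in\fd$ with $\beta(at^2)\neq0$. Since $\sum c(\fd)/\mathrm N\fd$ converges, the error made in replacing $w$ by $w^Y$ tends to zero with $1/Y$, uniformly in $t$.
\end{proof}

\section{The Whittaker functional on $\wt{\Sp}_{2n}$-representations}

We first compute the local forms on $I_n(\mu)$. We then formulate the global statement to be proved by induction, bound the automorphic forms involved, and deal with $n=1$.

\subsection{Local theory}

Let $k$ be a nonarchimedean local field of characteristic zero. The representation $I_n(\mu)$ of $\wt G_n(k)$ can be reducible only if $e(\mu)\in\frac12+\mathbb Z$; see \cite{KR} and \cite[\S7]{GI}. Throughout this subsection we assume that $|e(\mu)|<\frac12$ and that $I_n(\mu)$ is given an invariant inner product. We set $I_0(\mu)=\C$.

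\subsubsection{The Fourier--Jacobi module}

The isomorphism in the next lemma is essentially due to Ikeda \cite{I1}; see also \cite{IY}.

\begin{lemma}\label{localFJ}
Let $a\in k^\times$. The $(Z,\psi_a)$-coinvariants of $I_n(\mu)$ are isomorphic to the irreducible $\wt J(k)$-module $\omega_a^J\otimes I_{n-1}(\mu\chi_a)$. Write $y\mapsto e_y(\varphi)\in I_{n-1}(\mu\chi_a)$ for the image of $\varphi$. There is an invariant inner product on $I_{n-1}(\mu\chi_a)$ for which
\begin{equation}\label{trans}
\cJ_a(\varphi)=\int_{k^{n-1}}\|e_y(\varphi)\|^2\,dy,\qquad
\cL_{(a)\perp T'}(\varphi)=|2a|^{1-n}\cL_{T'}\big(e_0(\varphi)\big).
\end{equation}
In particular, $\cL_T\neq0$ on $I_n(\mu)$ for every $T\in\Sym_n^*(k)$.
\end{lemma}

\begin{proof}
View $I_n(\mu)$ as a space of sections over the variety of Lagrangians. On the closed set of Lagrangians containing $\xi_0$, the group $Z$ acts trivially on sections. This set contributes nothing to the coinvariants.

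The complement is the $J$-orbit of $Xw$, where $w$ is the Weyl element of the copy of $\SL_2$ that contains $Z$ and commutes with $G_{n-1}$. The stabilizer of $Xw$ in $J$ is $UP_{n-1}$, where $U$ consists of the $\bn(x)$ for which the diagonal blocks of $x$, of sizes $1$ and $n-1$, vanish. Thus the map
\begin{equation}\label{jacquet}
\varphi\longmapsto\Big(j\mapsto\int_k\varphi(w\bz(x)j)\psi(-ax)\,dx\Big),
\end{equation}
with the integral taken over a large lattice, identifies the coinvariants with the unnormalized compact induction
\[
\ind_{ZU\wt P_{n-1}}^{\wt J}\big(\psi_a\otimes\chi_\psi^n\,\mu(\det)|\det|^{(n+1)/2}\big).
\]
On the other hand, evaluation at $0$ realizes the restriction of $\omega_a^J$ to $V\wt P_{n-1}$ as the representation compactly induced from $\psi_a\otimes\chi_\psi\chi_a(\det)|\det|^{1/2}$. Hence $\Phi\otimes f\mapsto\big(j\mapsto\omega_a^J(j)\Phi(0)\,f(j)\big)$, with $f$ extended trivially on $V$, identifies $\omega_a^J\otimes I_{n-1}(\mu\chi_a)$ with the same space.

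By Lemma \ref{density}, $\cJ_a$ is an invariant inner product on this module. This gives the first formula of \eqref{trans}. For the second, write $x=\left(\begin{smallmatrix}x_0&b\\{}^tb&x'\end{smallmatrix}\right)$ and choose large lattices for $x'$, $b$ and $x_0$, in that order. The integral over $x_0$ gives
\[
\int_{k^{n-1}}\psi\big(2a\,y\,{}^tb+a\,yx'\,{}^ty\big)\,\big(\bn(x')e_y(\varphi),e_y(\varphi)\big)\,dy .
\]
The integral over $b$ replaces $\psi(2a\,y\,{}^tb)\,dy$ by a measure of mass $|2a|^{1-n}$ supported near $y=0$. The integral over $x'$ against $\psi(-\tr T'x')$ then gives the formula. The last assertion follows by diagonalizing $T$ and using induction.
\end{proof}

\subsubsection{Unramified values}

Suppose now that the residue cardinality $q$ is odd and that $\mu$ and $\psi$ are unramified. Let $\varpi$ be a uniformizer and $K=G_n(\cO)$. Let $\varphi^0$ be the spherical vector with $\varphi^0(1)=1$, and scale the inner product so that $\|\varphi^0\|=1$. Put $\pi=\pi(\mu,\mu^{-1})$ and $\pi'=\pi\otimes\chi_{-1}^{\lfloor n/2\rfloor}$. In the next lemma, $\zeta$, $L$ and $\Lambda_n$ denote local factors.

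\begin{lemma}\label{unram}
Let $a\in\cO^\times$. Then $e_y(\varphi^0)=1_{\cO^{n-1}}(y)f$ for a spherical vector $f$, and
\[
\cJ_a(\varphi^0)=\frac{\zeta(2n)}{\zeta(n)L(\frac{n+1}2,\pi')}\quad(n\text{ even}),\qquad
\cJ_a(\varphi^0)=\frac{\zeta(2n)L(\frac n2,\pi'\otimes\chi_a)}{L(n,\pi,\ad)}\quad(n\text{ odd}).
\]
For $T\in\Sym_n^*(\cO)$ we have $\cL_T(\varphi^0)=\Lambda_n(\pi,T)$.
\end{lemma}

\begin{proof}
The $V(\cO)$-fixed vectors of $\omega_a^J$ are the multiples of $1_{\cO^{n-1}}$, which gives the first assertion. By \eqref{jacquet}, $f(1)$ is
\[
b(\mu)=\int_k\varphi^0(w\bz(x))\psi(-ax)\,dx .
\]
For $x\notin\cO$ define $\gamma(x)$ by $\int_{\cO}\psi(xr^2)\,dr=|x|^{-1/2}\gamma(x)$. Comparing $\varphi^0$ with the $n$-th power of the spherical section $g\mapsto\omega_1(g)1_{\cO^n}(0)$, we find
\[
\varphi^0(w\bz(x))=\mu(x)^{-1}|x|^{-(n+1)/2}\gamma(x)^n .
\]
The shells $|x|\geq q^2$ contribute zero. On the shell $|x|=q$ we have $\gamma(x)^2=\chi_{-1}(\varpi)$, and the integral of $\gamma(x)\psi(-ax)$ is $q^{1/2}\chi_a(\varpi)$. With $\lambda=\mu\chi_{-1}^{\lfloor n/2\rfloor}(\varpi)$, this yields
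\[
b(\mu)=1-\lambda q^{-(n+1)/2}\quad(n\text{ even}),\qquad b(\mu)=1+\chi_a(\varpi)\lambda q^{-n/2}\quad(n\text{ odd}).
\]

The spherical matrix coefficient can be computed from the pairing $\int_K\varphi\overline{\varphi'}\,dk$ between $I_n(\mu)$ and $I_n(\bar\mu^{-1})$, where $\vol(K)=1$. Its Fourier coefficient at $a$ depends only on the images in the coinvariants, so we may use sections supported on the open $J$-orbit. For these the pairing is $c$ times the integral over $UP_{n-1}\backslash J$, normalized so that the integral points have volume $1$. Here $c$ is the proportion of Lagrangians over the residue field that do not contain $\xi_0$:
\[
c=1-\frac{q^n-1}{q^{2n}-1}=\frac1{1+q^{-n}} .
\]
Taking the Fourier transform along $Z$ replaces each section by its image under \eqref{jacquet}. Therefore
\begin{equation}\label{bb}
\cJ_a(\varphi^0)=\frac{b(\mu)b(\mu^{-1})}{1+q^{-n}},
\end{equation}
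which is the stated formula.

A matrix $T\in\Sym_n^*(\cO)$ is $\GL_n(\cO)$-equivalent to some $(a)\perp T'$, and the value just found equals $\Lambda_n(\pi,T)/\Lambda_{n-1}(\pi\otimes\chi_a,T')$, with $\Lambda_0=1$. The last assertion now follows from \eqref{trans} by induction.
\end{proof}

\subsubsection{An estimate of matrix coefficients}

\begin{lemma}\label{wbound}
Suppose in addition that $n\geq2$ and $|e(\mu)|\leq\frac14$. Then $a\mapsto\cJ_a(\varphi^0)$ extends to a function on $k$ satisfying the hypotheses of Lemma \ref{mean}, with $C$ depending only on $n$.
\end{lemma}

\begin{proof}
The estimate on units follows from \eqref{bb}. Put $\phi(x)=(\bz(x)\varphi^0,\varphi^0)$, an $\cO$-periodic function with $\phi(0)=1$. We claim that
\begin{equation}\label{decay}
|\phi(x)|\ll(j+1)\,q^{-j(\frac{n+1}2-|e(\mu)|)}\qquad\text{for }|x|=q^j>1 .
\end{equation}
This gives $\int_{k\setminus\cO}|\phi|\ll q^{-1/4}$. The remaining assertions follow by Fourier inversion.

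We have $\phi(x)=\int_K\varphi^0(k\bz(x)k^{-1})\,dk$. Also $|\varphi^0(g)|=H(g)^{-s}$, where $s=\frac{n+1}2+e(\mu)\geq\frac54$ and $H(g)$ is the largest absolute value of an $n\times n$ minor of the last $n$ rows of $g$. The element $k\bz(x)k^{-1}$ is a transvection along a primitive vector $(\xi',\xi'')\in\cO^n\oplus\cO^n$, and this vector is uniformly distributed. With $\|\cdot\|$ the maximum norm, the transvection has
\[
H=\max\big(|1-x\,\xi'\,{}^t\xi''|,\ |x|\,\|\xi'\|^2\big).
\]

The event $\|\xi'\|=q^{-i}$ has probability at most $2q^{-ni}$. If $i>j$ then $H=1$, and these $i$ contribute $O(q^{-nj})$. Let $i\leq j$ and fix $\xi'$. Then $H\geq q^{j-2i}$, and the probability that $H\leq q^l$ is at most $2q^{l+i-j}$. So the conditional mean of $H^{-s}$ is
\[
\ll\sum_{l\geq j-2i}q^{l+i-j-ls}\ll q^{-js+i(2s-1)} .
\]
Thus $i$ contributes $O(q^{-js+2ie(\mu)})$. Summing over $0\leq i\leq j$ proves \eqref{decay}.
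\end{proof}

\subsection{Global theory}

\subsubsection{The statement to be proved}\label{statement}

Let $\Sigma$ be a finite set containing the archimedean places, such that $\pi_v=\pi(\mu_v,\mu_v^{-1})$ for $v\notin\Sigma$. Then $|e(\mu_v)|<\frac12$, and $|e(\mu_v)|\leq\frac14$ at the unramified places by \cite{GJ}. Put $I^\Sigma=\otimes_{v\notin\Sigma}I_n(\mu_v)$.

Let $\cA_n(\pi,\Sigma)$ be the closed span of the irreducible subrepresentations of $L^2(G_n(F)\backslash\wt G_n(\A))$ whose component outside $\Sigma$ is $I^\Sigma$. Each closed invariant subspace $\cH$ of it is a Hilbert tensor product $\cH_\Sigma\otimes I^\Sigma$. For $\varphi^\Sigma=\otimes\varphi_v\in I^\Sigma$ and $T\in\Sym_n^*(F)$, define
\[
\cL_T^\Sigma(\varphi^\Sigma)=\Lambda_n^\Sigma(\pi,T)\prod_{v\notin\Sigma}\frac{\cL_T(\varphi_v)}{\Lambda_{n,v}(\pi,T)},
\]
where $\Lambda_n^\Sigma$ is formed with partial $L$-functions. By Lemma \ref{unram}, almost every factor is $\|\varphi_v\|^2$. We allow any choice of local inner products for which $\prod_v\|\varphi_v\|^2$ converges absolutely.

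Call $T$ \emph{good} if $L(\frac12,\pi\otimes\chi_{\det T})\neq0$. By Lemma \ref{localFJ}, $\cL_T^\Sigma\neq0$ exactly when $T$ is good. We shall prove the following.

\medskip
\noindent$(\mathrm P_n)$\quad\emph{For all $\pi$ and $\Sigma$, for $\cH=\cA_n(\pi,\Sigma)$, and for every smooth $\varphi_\Sigma\in\cH_\Sigma$, the measure $\nu_{\varphi_\Sigma}$ is carried by $\Sym_n^*(F_\Sigma)$, and}
\begin{equation}\label{Pn}
|\ell_T(\varphi_\Sigma\otimes\varphi^\Sigma)|^2=\tfrac12\,\cL_T(\varphi_\Sigma)\,\cL_T^\Sigma(\varphi^\Sigma)
\qquad\big(T\in\Sym_n^*(F),\ \varphi^\Sigma\in I^\Sigma\big).
\end{equation}

The statement for a larger set $\Sigma$ implies it for a smaller one. Both sides of \eqref{Pn} are continuous in the smooth topology, so it also suffices to treat finite sums of irreducible subrepresentations.

We record that
\begin{equation}\label{null}
\nu_{\varphi_\Sigma}\big(\{T:\ T_{11}\notin F_\Sigma^\times\}\big)=0 .
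\end{equation}
Otherwise $\cH$ would contain a nonzero vector fixed by $Z(F_v)$ for some $v\in\Sigma$. By the Howe--Moore theorem \cite{HM} it would be fixed by all unipotent elements at $v$, and by strong approximation it would be constant. This is incompatible with the components outside $\Sigma$.

\begin{lemma}\label{vanish}
Let $\cH\subset\cA_n(\pi,\Sigma)$ be a closed invariant subspace and let $\mathfrak c$ be a class. If $\ell_T$ vanishes on $\cH$ for all rational $T\in\mathfrak c$, then $\cL_T$ vanishes on $\cH_\Sigma$ for all $T\in\mathfrak c$.
\end{lemma}

\begin{proof}
Let $\hat\rho\in C_c^\infty(\mathfrak c)$, and let $f$ be the result of applying $\rho$ to a smooth vector of $\cH$. Every $\wt G_n(\A^\Sigma)$-translate of $f$ has all its Fourier coefficients along $[N]$ equal to zero, the degenerate ones included. So $f$ vanishes on $G_n(F)\wt G_n(\A^\Sigma)$, which is dense by weak approximation. Hence $f=0$, and \eqref{planch} gives the lemma.
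\end{proof}

\subsubsection{The estimate of automorphic forms}

Let $\fS$ be a Siegel set of $G_n(\A)$ for the Borel subgroup whose image in $\GL_n$ is upper triangular. An element of $\fS$ has torus part $\bm(\diag(a_1,\dots,a_n))$ with $|a_1|\gg\dots\gg|a_n|\gg1$. Let $\delta$ be the modulus character of the Borel subgroup, and put $\alpha=|a_1\cdots a_n|$. The function $\delta\alpha^{-1/2}$ is integrable on $\fS$.

\begin{lemma}\label{growth}
Let $\sigma$ be irreducible of type $(\pi,n)$.
\begin{itemize}
\item[(i)] The constant terms of $\sigma$ have cuspidal components only on Levi subgroups $\GL_2^s\times G_{n-2s}$. There the normalized exponent has real part
\[
-\Big(\frac{n-1}2,\frac{n-1}2,\ \frac{n-3}2,\frac{n-3}2,\ \dots,\ \frac{n-2s+1}2,\frac{n-2s+1}2,\ 0,\dots,0\Big).
\]
\item[(ii)] Let $\varphi\in\sigma$ be smooth. If $n\geq3$, then $|\varphi|^2\ll\delta\alpha^{-3/2}$ on $\fS$. If $n=2$ and $\varphi_N$ is the constant term along $N$, then on $\fS$
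\[
|\varphi|^2\ll\delta\alpha^{-1/2}|a_2/a_1|,\qquad|\varphi-\varphi_N|^2\ll\delta\alpha^{-3/2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) We use the geometric lemma, in the form of \cite{T,HaM}. The normalized Jacquet module of $I_n(\mu_v)$ for the Levi subgroup $\GL_r\times G_{n-r}$ is glued from pieces indexed by $p+p'=r$. After the twist by $\chi_\psi^n$ is removed, the $\GL_r$-factor of such a piece is induced from the character
\[
\mu_v|\det|^{-(n-p)/2}\otimes\mu_v^{-1}|\det|^{-(n-p')/2}\quad\text{of }\GL_p\times\GL_{p'} .
\]
The other factor is induced from the character $\chi_\psi^n\mu_v|\det|^{(p-p')/2}$ of $\wt P_{n-r}$.

Consider a cuspidal component on a proper Levi subgroup whose first block is $\GL_r$. Local components of cusp forms on $\GL_r$ are generic, so $p,p'\leq1$. If $r=1$, we obtain a Hecke character $\eta$ with $\eta_v\in\{\mu_v,\mu_v^{-1}\}$ for almost all $v$. Then $\pi$ is nearly equivalent to $\eta\boxplus\eta^{-1}$, which contradicts \cite{JS}. So $r=2$ and $p=p'=1$. The first block has exponent $-\frac{n-1}2$, and the other blocks come from a Jacquet module of $I_{n-2}(\mu_v\chi_{-1})$. Repeating the argument proves (i).

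(ii) Let $\varphi$ be finite under the maximal compact subgroup. By \cite[I.4.1]{MW}, up to powers of logarithms, $|\varphi|$ is bounded on $\fS$ by a finite sum of terms $\delta^{1/2}\prod_i|a_i|^{\kappa_i}$. Here $\kappa$ is an exponent from (i), plus any vector we choose in the span of the roots of its Levi subgroup.

For $n\geq3$ we choose the last $n-2s$ entries of $\kappa$ to be $-1$. The first $2s$ entries of $-\kappa$ are non-increasing and have sum $s(n-s)\geq2s$. Hence $\kappa_1+\dots+\kappa_j\leq-j$ for all $j$, and $\prod_i|a_i|^{\kappa_i}\ll\alpha^{-1}$. For $n=2$ we can take $\kappa=(-1,0)$. This proves both bounds for $|\varphi|^2$.

The bounds extend to smooth vectors. Indeed, these are convolutions of finite vectors with archimedean Schwartz functions \cite[Chapter 11]{Wal}. Moreover, by reduction theory, $|a_1\cdots a_j|^{-1}$ is comparable with the least height at $g$ of a rational isotropic $j$-plane. So our majorants, as functions on $[G_n]$, change at most polynomially under right translation.

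Finally let $n=2$. By (i), $\varphi_N$ is the only proper constant term that can be nonzero. The alternating sum of all constant terms is rapidly decreasing on $\fS$ \cite[I.2.12]{MW}, and here it is $\varphi-\varphi_N$.
\end{proof}

\subsubsection{Rank one}

\begin{proposition}\label{base}
$(\mathrm P_1)$ holds.
\end{proposition}

\begin{proof}
The assertion on measures is \eqref{null}. Representations of type $(\pi,1)$ are cuspidal by Lemma \ref{growth}, and their local components show that they are orthogonal to the elementary theta series. Waldspurger \cite{W1,W3} proved that they occur with multiplicity one, and that for $a\in F^\times$ at most one of them is $\psi_a$-generic at every place. He also proved that $\ell_a$ is nonzero on that one if and only if $L(\frac12,\pi\otimes\chi_a)\neq0$. In that case its $\psi_a$-theta lift is $\pi\otimes\chi_a$.

When $\ell_a\neq0$ on an irreducible $\sigma$, formula \eqref{Pn} for $\sigma$ is the main theorem of \cite{Q1}, applied to $\psi_a$. On every other irreducible summand both sides vanish, because either the central value or a local form is zero.
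\end{proof}

\section{Periods over the Jacobi Group}

From now on $n\geq2$. The set $\Sigma$ contains the archimedean and dyadic places, and $\pi$ and $\psi$ are unramified outside it. We let $\sigma=\sigma_\Sigma\otimes I^\Sigma$ be the space of smooth vectors in a finite sum of irreducible subrepresentations of $\cA_n(\pi,\Sigma)$. The spherical unit vector of $I^\Sigma$ is denoted $\varphi^0$, and $K^\Sigma=\prod_{v\notin\Sigma}K_v$.

We recover the Petersson norm from integrals over translates of $[J]$. For cusp forms, Step 1 of the following proof is enough. Step 2 handles the growth of residual forms.

\begin{proposition}\label{equi}
Let $\varphi=\int_{F_\Sigma}\rho_1(x)\sigma(\bz(x))\varphi'\,dx$, where $\varphi'\in\sigma$ is fixed by $K^\Sigma$ and $\rho_1\in\cS(F_\Sigma)$ has integral zero. Then $\int_{[J]}|\varphi(j\bh(t))|^2\,dj$ is finite, and it tends to $\|\varphi\|^2$ as $t\to0$.
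\end{proposition}

\begin{proof}
Let $m_t$ be the probability measure $\beta\mapsto\int_{[J]}\beta(j\bh(t))\,dj$ on $[G_n]$.

\emph{Step 1.} Let $\Phi\geq0$ be a function on $\A^{2n}$ of integral $1$, of the following form. At $\Sigma$ it is continuous and supported near $\xi_0$. At each $v\notin\Sigma$ it is the characteristic function of the primitive vectors. Write each $\eta$ in its support as $\xi_0k_\eta$, where $k_\eta$ is close to $1$ at $\Sigma$ and lies in $K^\Sigma$ outside $\Sigma$. Put
\[
E_t(g)=|t|^{2n}\sum_{\xi\in F^{2n}\setminus\{0\}}\Phi(t\xi g).
\]
Under $g\mapsto\xi_0g$, the quotient of the Tamagawa measures on $J(\A)\backslash G_n(\A)$ becomes the Haar measure of $\A^{2n}$; see \cite{We}. Unfolding gives
\begin{equation}\label{unfold}
\int_{[G_n]}\beta(g)E_t(g)\,dg=\int_{\A^{2n}}\Phi(\eta)\int_{[J]}\beta\big(j\bh(t)k_\eta\big)\,dj\,d\eta .
\end{equation}
In particular $\int E_t=1$. For fixed $g$, counting primitive lattice points by M\"obius inversion shows that $E_t(g)\to1$. Since $E_t\geq0$, it follows that $E_t\to1$ in $L^1([G_n])$.

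Now let $\beta\in C_c([G_n]/K^\Sigma)$. It is uniformly continuous, so shrinking the support of $\Phi$ in \eqref{unfold} gives $m_t(\beta)\to\int\beta$.

\emph{Step 2.} Choose $\fS$ with $G_n(\A)=G_n(F)\fS$. Let $C_Y\subset[G_n]$ be the image of $\{g\in\fS:\alpha\leq Y\}$, a relatively compact set. It remains to show that
\begin{equation}\label{tail}
\lim_{Y\to\infty}\ \sup_t\int_{[G_n]\setminus C_Y}|\varphi|^2\,dm_t=0 .
\end{equation}
For a nonzero $\xi\in F^{2n}$ and $g$ in a Siegel set, define
\[
B(\xi,g)=\begin{cases}\delta\alpha^{-1/2}|a_2/a_1|,&\text{if }n=2\text{ and }\xi\notin X,\\ \delta\alpha^{-3/2},&\text{otherwise}.\end{cases}
\]
Suppose $g=\gamma j\bh(t)\in\fS$ with $\gamma\in G_n(F)$ and $j\in J(\A)$, and put $\xi=\xi_0\gamma^{-1}$. We claim that $|\varphi(g)|^2\ll B(\xi,g)$. This is immediate from Lemma \ref{growth} unless $n=2$ and $\xi\in X$. In that case $gZ(\A)g^{-1}$ is the group of transvections along $\xi$, which lies in $N(\A)$. Hence $\varphi_N(g)=\varphi'_N(g)\int\rho_1=0$, and the bound for $\varphi-\varphi_N$ applies.

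Right multiplication by the $k_\eta$ moves $\fS$ into a fixed larger Siegel set $\fS'$ and changes the $|a_i|$ by bounded factors. Averaging over $\eta$ and unfolding as in \eqref{unfold}, we bound the integral in \eqref{tail} by a constant times
\begin{equation}\label{major}
\int_{g\in\fS',\ \alpha\gg Y}|t|^{2n}\sum_{\xi\neq0}B(\xi,g)\Phi(t\xi g)\,dg .
\end{equation}
An element of $\fS'$ is its torus part times an element of a fixed compact set. Counting each coordinate of $\xi$ separately, we get
\[
E_t(g)\ll\prod_{i=1}^n\big(|t|+|a_i|^{-1}\big)\big(|t|+|a_i|\big)\ll\prod_{i=1}^n\big(1+|ta_i|\big)\ll\alpha .
\]
If $n=2$ and some $\xi\notin X$ contributes, the product formula gives $|ta_2|\ll1$, and then $E_t(g)\ll|a_1/a_2|$. In all cases the integrand of \eqref{major} is $O(\delta\alpha^{-1/2})$, uniformly in $t$. This proves \eqref{tail}.
\end{proof}

For $a\in F^\times$, put $H_a(\varphi)=\int_{[J]}|\varphi_a(j)|^2\,dj$. This is finite for every $\varphi\in\sigma$. To see it, enlarge $\Sigma$ and choose $\rho_1$ of integral zero with $\int\rho_1(x)\psi(ax)\,dx=1$; applying $\rho_1$ does not change $\varphi_a$ on $\wt J(\A)$. By the closed graph theorem, $\varphi\mapsto\varphi_a$ is a continuous $\wt J(\A)$-map from $\sigma$ to $L^2(J(F)\backslash\wt J(\A))$. In particular its values are smooth vectors.

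\section{The Transfer of Whittaker functionals}

In this section we assume $(\mathrm P_{n-1})$ and prove $(\mathrm P_n)$ for $\sigma$. We first transfer $\ell_T$ to $\wt G_{n-1}$. Put $\cJ_a^\Sigma=\prod_{v\notin\Sigma}\cJ_a$. This product converges absolutely by Lemma \ref{wbound}.

\begin{lemma}\label{descent}
Let $a\in F^\times$. There are a closed invariant subspace $\cH^a\subset\cA_{n-1}(\pi\otimes\chi_a,\Sigma)$ and a continuous $\wt J(F_\Sigma)$-map $\varphi_\Sigma\mapsto\big(y\mapsto e_y(\varphi_\Sigma)\big)$, from $\sigma_\Sigma$ to the smooth vectors of $\omega_a^J\otimes\cH^a_\Sigma$, such that
\begin{align}
H_a(\varphi_\Sigma\otimes\varphi^\Sigma)&=\cJ_a^\Sigma(\varphi^\Sigma)\int_{F_\Sigma^{n-1}}\|e_y(\varphi_\Sigma)\|^2\,dy,\label{desc1}\\
|\ell_T(\varphi_\Sigma\otimes\varphi^\Sigma)|^2&=\tfrac12\,|2a|_\Sigma^{1-n}\,\cL_{T'}\big(e_0(\varphi_\Sigma)\big)\,\cL_T^\Sigma(\varphi^\Sigma)\label{desc2}
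\end{align}
for $T=(a)\perp T'$ with $T'\in\Sym_{n-1}^*(F)$.
\end{lemma}

\begin{proof}
Multiplication by the theta functions $j\mapsto\sum_{y\in F^{n-1}}\omega_a^J(j)\Phi(y)$ identifies
\[
L^2(\A^{n-1})\otimes L^2\big(G_{n-1}(F)\backslash\wt G_{n-1}(\A)\big)
\]
isometrically with the part of $L^2(J(F)\backslash\wt J(\A))$ on which $Z(\A)$ acts by $\psi_a$. Thus $\varphi_a$ corresponds to a Schwartz function $y\mapsto f_y$ on $\A^{n-1}$. If $x'$ is the lower right block of $x$, then
\[
\varphi_a(\bn(x))=\sum_{y\in F^{n-1}}\psi\big(a\,(1,y)\,x\,{}^t(1,y)\big)f_y(\bn(x')).
\]
Consequently
\begin{equation}\label{coef}
\ell_{(a)\perp T'}(\varphi)=\ell_{T'}(f_0).
\end{equation}

The closure of $\{\varphi_a:\varphi\in\sigma\}$ is $\wt J(\A)$-invariant. So it equals $L^2(\A^{n-1})\otimes\cH^a$ for a closed $\wt G_{n-1}(\A)$-invariant space $\cH^a$. By Lemma \ref{localFJ}, the map $\varphi\mapsto\varphi_a$ factors through
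\[
\sigma_\Sigma\otimes\bigotimes_{v\notin\Sigma}\big(\omega^J_a\otimes I_{n-1}(\mu_v\chi_a)\big).
\]
The second factor is irreducible and admissible, with inner product $\cJ_a^\Sigma$. Schur's lemma now gives $\cH^a=\cH^a_\Sigma\otimes\bigotimes_{v\notin\Sigma}I_{n-1}(\mu_v\chi_a)$, together with a factorization
\[
f_y=e_{y_\Sigma}(\varphi_\Sigma)\otimes\bigotimes_{v\notin\Sigma}e_{y_v}(\varphi_v).
\]
This proves \eqref{desc1}.

The continuous spectrum is a countable sum of direct integrals of induced representations \cite[Chapter VI]{MW}. A prescribed local component occurs in these only for a null set of parameters. So $\cH^a$ lies in the discrete spectrum, and hence in $\cA_{n-1}(\pi\otimes\chi_a,\Sigma)$.

We may therefore apply $(\mathrm P_{n-1})$ to \eqref{coef}. The quotient $\Lambda_n(\pi,T)/\Lambda_{n-1}(\pi\otimes\chi_a,T')$ is an absolutely convergent Euler product. By \eqref{trans} and the product formula,
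\[
\cL_{T'}^\Sigma\big(\otimes_ve_0(\varphi_v)\big)=|2a|_\Sigma^{1-n}\,\cL_T^\Sigma(\varphi^\Sigma).
\]
This gives \eqref{desc2}.
\end{proof}

Next we compare different values of $a$. We use the following nonvanishing theorem \cite{W3}, \cite[Theorem B]{FH}. Suppose $\epsilon(\frac12,\pi\otimes\chi_{d_0})=1$ and let a finite set of places be given. Then there is $d\in F^\times$ such that $d/d_0$ is a square at these places and $L(\frac12,\pi\otimes\chi_d)\neq0$.

\begin{lemma}\label{chain}
Let $T_1$ and $T_2$ be good matrices in the same class. There is a good $T_3$ in this class that represents an element of $F^\times$ in common with $T_1$, and an element of $F^\times$ in common with $T_2$.
\end{lemma}

\begin{proof}
Two nondegenerate forms represent a common nonzero number exactly when their orthogonal difference is isotropic. By the Hasse--Minkowski theorem this can be checked locally.

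If $n\geq3$, take $T_3=T_1$. The form $T_1\perp-T_2$ is hyperbolic at the places of $\Sigma$. It is isotropic at all other places because its dimension is at least $5$.

Let $n=2$. We may assume $T_1=\diag(a,b)$. Choose a finite set $R$ disjoint from $\Sigma$ such that $(a)\perp-T_2$ is unimodular outside $\Sigma\cup R$. For $v\notin\Sigma$ we have $\epsilon(\frac12,\pi_v\otimes\chi_d)=\chi_{d,v}(-1)$. By the product formula, the global root number of $\pi\otimes\chi_d$ thus depends only on the square class of $d$ in $F_\Sigma^\times$. It equals $1$ for $d=ab$, since $T_1$ is good.

By the nonvanishing theorem there is $b'\in F^\times$ such that $T_3=\diag(a,b')$ is good, $b'/b$ is a square in $F_\Sigma$, and $\det T_3/\det T_2$ is a nonsquare at every place of $R$. The form $T_3\perp-T_2$ is hyperbolic at $\Sigma$. At the places of $R$ it is quaternary with nonsquare discriminant. Elsewhere it contains a unimodular ternary form. So it is isotropic everywhere. Finally, $T_3$ and $T_1$ both represent $a$.
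\end{proof}

\begin{proposition}\label{family}
There is a covariant family of continuous forms $h_T$ on $\sigma_\Sigma$ such that
\begin{align}
|\ell_T(\varphi_\Sigma\otimes\varphi^\Sigma)|^2&=\tfrac12\,h_T(\varphi_\Sigma)\,\cL_T^\Sigma(\varphi^\Sigma)&&\big(T\in\Sym_n^*(F)\big),\label{h1}\\
h_{(a)\perp T'}(\varphi_\Sigma)&=|2a|_\Sigma^{1-n}\,\cL_{T'}\big(e_0(\varphi_\Sigma)\big)&&\big(a\in F^\times,\ T'\in\Sym_{n-1}^*(F_\Sigma)\big).\label{h2}
\end{align}
In \eqref{h2}, $e_0$ is the map attached to $a$ in Lemma \ref{descent}.
\end{proposition}

\begin{proof}
For $g\in\GL_n(F)$ we have $\ell_{T[g]}=\ell_T\circ\sigma(\bm(g))$. The product formula gives
\[
\cL^\Sigma_{T[g]}(\varphi^\Sigma)=|\det g|_\Sigma^{n+1}\,\cL^\Sigma_T\big(\bm(g)\varphi^\Sigma\big).
\]
Diagonalize $T$ over $F$ and apply \eqref{desc2}. If $T$ is not good, then $\ell_T=0$ and $\cL_T^\Sigma=0$. If $T$ is good, then \eqref{h1} holds for a unique continuous form $h_T$. These forms satisfy \eqref{cov} for rational $g$, and they satisfy \eqref{h2} whenever $(a)\perp T'$ is rational and good.

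For $g'\in\GL_{n-1}(F_\Sigma)$, the formulas for $\omega_a^J$ show that $e_0\big(\sigma(\bm(\diag(1,g')))\varphi_\Sigma\big)$ equals $|\det g'|_\Sigma^{1/2}\,\bm(g')e_0(\varphi_\Sigma)$, up to a scalar of absolute value $1$. Together with the covariance of $\cL_{T'}$, this shows:
\begin{itemize}
\item[$(*)$] The right side of \eqref{h2} satisfies \eqref{cov} for all $g=\diag(1,g')$.
\end{itemize}

Let $T$ be good, and assume as we may that it is diagonal. The form $h_T$ is invariant under $\SO(T)(F)$. By weak approximation and continuity it is invariant under $\SO(T)(F_\Sigma)$. By $(*)$ it is also invariant under $\diag(1,\dots,1,-1)$ at each single place of $\Sigma$. So it is invariant under $\OO(T)(F_\Sigma)$.

For good $T_1,T_2$ in one class, write $T_1\approx T_2$ if \eqref{cov} holds for some $g\in\GL_n(F_\Sigma)$ with $T_2=T_1[g]$. It then holds for every such $g$. This is an equivalence relation, and it contains rational equivalence.

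Suppose $T_1$ and $T_2$ both represent $a\in F^\times$. After rational changes of basis, $T_i=(a)\perp T_i'$. By Witt cancellation, $T_1'$ and $T_2'$ are equivalent over $F_\Sigma$, so $(*)$ gives $T_1\approx T_2$. By Lemma \ref{chain}, any two good matrices in one class are therefore related. Hence $h_T$ extends uniquely to a covariant family on each class containing a good matrix. On the other classes we put $h_T=0$. Now \eqref{h1} holds for all $T$.

It remains to prove \eqref{h2}. Suppose the class of $(a)\perp T'$ contains a good matrix $T_0$. Diagonalize $T'$, replace all entries but the last by rational numbers in the same square classes, and choose the last so that the determinant is $a^{-1}\det T_0$. This gives a rational $T''$ in the class of $T'$ with $(a)\perp T''$ good. So \eqref{h2} holds for $T''$, and by $(*)$ it holds for $T'$.

Suppose instead that the class contains no good matrix. By $(\mathrm P_{n-1})$, $\ell_{T''}$ vanishes on $\cH^a$ for all rational $T''$ in the class of $T'$. By Lemma \ref{vanish}, both sides of \eqref{h2} are zero.
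\end{proof}

We now identify $h_T$ by averaging over $a$.

\begin{proposition}\label{identify}
We have $h_T=\cL_T$ for all $T\in\Sym_n^*(F_\Sigma)$, and every $\nu_{\varphi_\Sigma}$ is carried by $\Sym_n^*(F_\Sigma)$. Moreover,
\begin{equation}\label{FJ}
H_a(\varphi_\Sigma\otimes\varphi^\Sigma)=\cJ_a(\varphi_\Sigma)\,\cJ_a^\Sigma(\varphi^\Sigma),\qquad a\in F^\times .
\end{equation}
\end{proposition}

\begin{proof}
For $\phi\in\sigma_\Sigma$ and $a\in F_\Sigma^\times$, define
\[
\beta_\phi(a)=|2a|_\Sigma^{n-1}\int_{F_\Sigma^{n-1}}\int_{\Sym_{n-1}^*(F_\Sigma)}h_{((a)\perp T')[u(y)]}(\phi)\,dT'\,dy .
\]
By \eqref{coord}, this is the density of the image of $h_T(\phi)\,dT$ under $T\mapsto T_{11}$. Covariance gives
\begin{equation}\label{scale}
\beta_{\sigma(\bh(t))\phi}(a)=|t|_\Sigma^2\,\beta_\phi(at^2),\qquad t\in F_\Sigma^\times .
\end{equation}

Let $a$ be rational. We have $e_0(\sigma(\bm(u(y)))\phi)=e_y(\phi)$. By $(\mathrm P_{n-1})$, the integral of $\cL_{T'}(e_y(\phi))$ over $T'$ is $\|e_y(\phi)\|^2$. So \eqref{h2} gives $\beta_\phi(a)=\int\|e_y(\phi)\|^2\,dy$, and \eqref{desc1} becomes
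\begin{equation}\label{Hbeta}
H_a(\phi\otimes\varphi^\Sigma)=\beta_\phi(a)\,\cJ_a^\Sigma(\varphi^\Sigma).
\end{equation}
In particular $\beta_\phi(a)$ is finite and continuous in $\phi$. Every square class of $F_\Sigma^\times$ contains a rational number, so \eqref{scale} shows that $\beta_\phi$ is continuous on $F_\Sigma^\times$.

Fix $\varphi_\Sigma$. Let $\hat\rho$ be smooth and compactly supported in $\{T:T_{11}\in F_\Sigma^\times\}$. Put $\phi=\sigma(\rho)\varphi_\Sigma$ and $\varphi=\phi\otimes\varphi^0$. We have
\[
h_T(\phi)=|\hat\rho(T)|^2\,h_T(\varphi_\Sigma),
\]
by \eqref{h1} for good $T$ and then by covariance in general. So $\beta_\phi$ has compact support. Proposition \ref{equi} applies to $\varphi$: take $\varphi'=\varphi$, and take $\rho_1$ with Fourier transform equal to $0$ at $0$ and to $1$ on the projection of the support of $\hat\rho$.

The constant term of $\varphi$ along $Z$ vanishes on $\wt J(\A)\bh(t)$. Parseval's identity on $[Z]$, with \eqref{Hbeta} and \eqref{scale}, gives
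\[
\int_{[J]}|\varphi(j\bh(t))|^2\,dj=\sum_{a\in F^\times}H_a\big(\sigma(\bh(t))\varphi\big)=|t|^2\sum_{a\in F^\times}\cJ_a^\Sigma(\varphi^0)\,\beta_\phi(at^2).
\]
Let $t\to0$. The left side tends to $\|\phi\|^2$ by Proposition \ref{equi}. The right side tends to $\int\beta_\phi(a)\,da$ by Lemmas \ref{wbound} and \ref{mean}. In view of \eqref{planch}, we have proved
\[
\int|\hat\rho|^2\,d\nu_{\varphi_\Sigma}=\int_{\Sym_n^*(F_\Sigma)}|\hat\rho(T)|^2\,h_T(\varphi_\Sigma)\,dT .
\]
Since $\hat\rho$ is arbitrary, and by \eqref{null}, the measure $\nu_{\varphi_\Sigma}$ is carried by $\Sym_n^*(F_\Sigma)$ and equals $h_T(\varphi_\Sigma)\,dT$ there. The densities $h_T(\varphi_\Sigma)$ and $\cL_T(\varphi_\Sigma)$ are both continuous, so they agree everywhere. For the same reason $\beta_{\varphi_\Sigma}(a)=\cJ_a(\varphi_\Sigma)$, and \eqref{Hbeta} gives \eqref{FJ}.
\end{proof}

\begin{theorem}\label{final}
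$(\mathrm P_n)$ holds for every $n\geq1$. The Theorem and the Corollary of the introduction hold.
\end{theorem}

\begin{proof}
Proposition \ref{base} is the case $n=1$. The inductive step follows from Propositions \ref{family} and \ref{identify}, with the reductions made in \S\ref{statement}. For $\sigma$ as in the Theorem, take $\Sigma$ large and polarize \eqref{Pn} and \eqref{FJ}. This gives (1) and (2).

We turn to the Corollary. Let $\cL_{T_v}\neq0$ on $\sigma_v$, and take $\Sigma$ containing $v$. The spectral measures are carried by the nondegenerate matrices, so at each other $u\in\Sigma$ there is $T_u$ with $\cL_{T_u}\neq0$ on $\sigma_u$. By Lemma \ref{vanish}, the class of $(T_u)_{u\in\Sigma}$ contains a rational $T$ with $\ell_T\neq0$ on $\sigma$. By \eqref{Pn}, $\cL_T$ has rank one on $\sigma_\Sigma$. By covariance, $\cL_{T_v}$ has rank one on $\sigma_v$. With Lemma \ref{density}(iii), this proves (i). The argument also shows that some $\ell_T$ with nondegenerate $T$ is nonzero on $\sigma$.

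Part (ii) is immediate from (1). For (iii), let $\sigma$ and $\sigma'$ be orthogonal and of type $(\pi,n)$. Polarizing \eqref{Pn} on $\sigma\oplus\sigma'$ gives $\ell_T(\varphi)\overline{\ell_T(\varphi')}=0$ for $\varphi\in\sigma$ and $\varphi'\in\sigma'$. So $\ell_T$ vanishes on one of them. If $\sigma\cong\sigma'$, then by (ii) it vanishes on both, for every nondegenerate $T$. We have just seen that this is impossible.
\end{proof}

\begin{remark}
Let $v$ be real with $\psi_v(x)=e^{2\boldsymbol\pi ix}$, where $\boldsymbol\pi=3.14\ldots$ Suppose $\varphi_v$ is a unit lowest weight vector of scalar weight $\kappa>\frac{n-1}2$. Its matrix coefficient at $\bn(x)$ is $\det(1-ix/2)^{-\kappa}$. By Siegel's gamma integral, $\cL_T(\varphi_v)$ vanishes unless $T>0$, and then
\[
\cL_T(\varphi_v)=\frac{(4\boldsymbol\pi)^{n\kappa}\,(\det T)^{\kappa-\frac{n+1}2}\,e^{-4\boldsymbol\pi\tr T}}{(4\boldsymbol\pi)^{n(n-1)/4}\,\prod_{j=0}^{n-1}\Gamma(\kappa-\frac j2)} .
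\]
At a finite place the local integral is a finite sum, by Lemma \ref{density}(iii). So for holomorphic Hilbert--Siegel forms of type $(\pi,n)$, of any level, the Theorem relates the Petersson norm to any nonzero Fourier coefficient.

Dividing by the formula for $n=1$ removes the central value. For even $n$ there remains, apart from zeta values and local factors, the product of $L(\frac{n+1}2,\pi\otimes\chi_{-1}^{n/2})$ with the values $L(j,\pi,\ad)$ for odd $j$, $3\leq j<n$. These are the $L$-values in the relation conjectured in \cite{I3} and proved in \cite{KK}.
\end{remark}

\end{document}
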